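\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\title{Subspace problems and the second\\ Brauer--Thrall conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}
\maketitle

\begin{abstract}
We prove the second Brauer--Thrall conjecture over an arbitrary infinite field, and more generally for artin algebras with infinite residue field: if there are infinitely many indecomposable modules, then for infinitely many $n$ there are infinitely many of length $n$. The conjecture was known for algebras over perfect fields. It follows that every representation-infinite artin algebra has a generic module. The proof uses neither multiplicative bases nor coverings. It rests on an inequality for matrix problems with arbitrary column transformations, which we obtain by comparing Weyr characteristics.
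\end{abstract}

Except in Corollary \ref{c:generic}, $k$ denotes an infinite field, which need not be perfect. The paper has three sections.

Section \ref{S1} is linear algebra. We show that if a subspace problem has finitely many orbits, then an indecomposable subspace has about half the dimension of the ambient space.

In Section \ref{S2} we consider an algebra with finitely many modules of each length. We attach subspace problems to its modules and deduce that the Auslander--Reiten translation changes the number of generators of an indecomposable module by a bounded amount.

In Section \ref{S3} we use this bound to prove that such an algebra is representation-finite. This is the second Brauer--Thrall conjecture (Theorem \ref{t:main}).

Each section opens with an introduction that states its result. The history of the conjecture is in Section \ref{s3.1}.

\section{Subspace problems}\label{S1}

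\subsection{Introduction}

Let $D$ be a finite dimensional division algebra over $k$, let $H$ be a finite dimensional right $D$-space, and let $E\subset\End_D(H)$ be a $k$-subalgebra containing the identity. The \emph{subspace problem} given by $E$ is to classify the $D$-subspaces of $H^n$ under the action of $GL_n(E)$. If a subspace is given by a matrix whose columns span it, then all column transformations are admissible and the row transformations are taken from $M_n(E)$.

For algebraically closed $k$, these problems belong to the linear matrix problems of Sergeichuk \cite[Section 2.5]{Ser}. They have been used to study modules since the work of Nazarova and Roiter \cite{NR}; see also \cite{GNRSV}.

\begin{theorem}\label{t:sub}
Suppose that $GL_2(E)$ has finitely many orbits on the $D$-subspaces of $H^2$. Let $V\subset H$ be a $D$-subspace whose stabilizer $\Lambda=\{f\in E\mid fV\subset V\}$ is local, and put $\delta=\dim_k\Lambda/\rad\Lambda$. Then
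\[
|\dim_kH-2\dim_kV|\le4\delta .
\]
\end{theorem}

For representations of posets, $\dim H-2\dim V$ is, up to sign, a partial derivative of the Tits form, and such a bound comes from the positivity of that form. This argument fails when $\Lambda$ has a large radical. We count instead pairs that consist of a subspace and an operator preserving it. Counts of this kind, arranged by the Jordan type of the operator, are familiar from quivers \cite{Hua}.

\subsection{Weyr characteristics}

Put $d=\dim_kD$. A nilpotent operator $T$ on a $D$-space is determined up to similarity by its \emph{Weyr characteristic} $(m_1,m_2,\dots)$, where $m_i=\rank_DT^{i-1}-\rank_DT^i$; compare \cite[Section 1.3]{Ser}. The sum of the $m_i$ is the $D$-dimension of the space. If two nilpotent operators have Weyr characteristics $m$ and $m'$, then the $D$-linear maps intertwining them form a $k$-space of dimension
\begin{equation}\label{e:hom}
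d\,(m,m'),\qquad\text{where }(m,m')=\sum_im_im_i'.
\end{equation}
Indeed, two Jordan blocks of sizes $a$ and $b$ contribute $d\min(a,b)$.

The next lemma is a variant of the regularity lemma of \cite{IQS}. Its proof uses the same idea, which goes back to Amitsur.

\begin{lemma}\label{l:even}
Let $\mathfrak r$ be a $k$-subspace of $\End_D(H)$ and let $j\ge1$. The largest $D$-rank of $T^j$ for $T\in M_2(\mathfrak r)$ is even.
\end{lemma}

\begin{proof}
Let $\sigma$ be the automorphism of $k(x,y)$ that interchanges $x$ and $y$, and let $Q$ be the division ring of fractions of the skew polynomial ring $k(x,y)[z;\sigma]$. It has dimension $4$ over its centre $L$. The ring $D\otimes_kQ$ is a central localization of the domain $D(x,y)[z;\sigma]$ and is finite dimensional over $L$. Hence it is a division ring, of dimension $4d$ over $L$.

Let $\bar L$ be an algebraic closure of $L$, so that $Q\otimes_L\bar L=M_2(\bar L)$. Since $k$ is infinite, the largest $k$-rank $\rho$ of $T^j$ on $H^2$ is also the largest $\bar L$-rank for $T\in\mathfrak r\otimes_kM_2(\bar L)$. It is attained at some $T$ in the Zariski dense subset $\mathfrak r\otimes_kQ$. This $T$ acts on $H\otimes_kQ$ by an operator that is linear over $D\otimes_kQ$, so the $L$-rank of $T^j$ on $H\otimes_kQ$ is divisible by $4d$. That rank equals $2\rho$, because $M_2(\bar L)$ is the sum of two column spaces. Thus $2d$ divides $\rho$.
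\end{proof}

\subsection{Proof of Theorem \ref{t:sub}}

By the dimension of a subset of a $k$-space we mean the dimension of its Zariski closure over $\bar k$. Put
\[
\mathfrak g=M_2(E),\qquad G=GL_2(E),\qquad \mathfrak r=\rad\Lambda .
\]
Let $U$ be a $D$-space with $\dim U=\dim H$, and put $u=\dim_k\End_D(U)$. Denote by $\mathcal N$ the set of pairs $(w,T)$ in which $w:U\to H^2$ is an injective $D$-linear map, $T\in\mathfrak g$, and $T(wU)\subset wU$. We estimate $\dim\mathcal N$ in two ways.

\setcounter{step}{0}
\begin{step}[the upper bound]
By hypothesis there are finitely many maps $w_i$ such that every pair in $\mathcal N$ has the form
\[
(gw_i\beta,\ g\sigma g^{-1}),\qquad g\in G,\quad\beta\in\Aut_D(U),\quad\sigma\in\Sigma_i,
\]
where $\Sigma_i\subset\mathfrak g$ is the stabilizer algebra of $w_iU$. For $s\in\Sigma_i$ write $sw_i=w_i\bar s$. The unit group of $\Sigma_i$ acts freely on the triples by
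\[
(g,\beta,\sigma)\mapsto(gs^{-1},\ \bar s\beta,\ s\sigma s^{-1}),
\]
and this action does not change the pair. The same holds over $\bar k$. Therefore
\begin{equation}\label{e:upper}
\dim\mathcal N\le\dim\mathfrak g+u .
\end{equation}
\end{step}

\begin{step}[a family of operators]
The elements of $M_2(\mathfrak r)$ are nilpotent and preserve $V^2$. Let $\Theta\subset M_2(\mathfrak r)$ be the nonempty open set on which the ranks of all powers, on $H^2$ and on $V^2$, are maximal. All $T\in\Theta$ have the same Weyr characteristic $v$ on $V^2$ and the same Weyr characteristic on $H^2$. By Lemma \ref{l:even}, the latter has the form $2h$ with integers $h_i$.

Let $\mathcal T=\{gTg^{-1}\mid g\in G,\ T\in\Theta\}$. We claim that
\begin{equation}\label{e:T}
\dim\mathcal T\ge\dim\mathfrak g-4\delta-2d\,(h,v)+d\,(v,v).
\end{equation}
Fix $T\in\Theta$ and put $\mathfrak s=\{\xi\in\mathfrak g\mid[\xi,T]\in M_2(\mathfrak r)\}$. This space contains $M_2(\Lambda)$. The differential of the conjugation map $G\times M_2(\mathfrak r)\to\mathfrak g$ at $(1,T)$ has image $[\mathfrak g,T]+M_2(\mathfrak r)$. Hence
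\begin{equation}\label{e:diff}
\dim\mathcal T\ge\dim\mathfrak g-\dim\mathfrak s+\dim M_2(\mathfrak r)
=\dim\mathfrak g-4\delta-\dim\bigl(\mathfrak s/M_2(\Lambda)\bigr).
\end{equation}

Take $\xi\in\mathfrak s$ and put $T'=[\xi,T]$. For all but finitely many $\lambda\in k$, the operators $T$ and $T+\lambda T'$ are similar on $V^2$. So the pencil
\[
\eta\mapsto\eta T-(T+\lambda T')\eta,\qquad\eta\in\End_D(V^2),
\]
has its generic rank at $\lambda=0$. The solution $\eta=1$ at $\lambda=0$ therefore extends to a power series solution $1+\lambda\eta_1+\cdots$, and $T'=[\eta_1,T]$ on $V^2$. Thus $\xi-\eta_1:V^2\to H^2$ commutes with $T$.

Consequently, the natural embedding of $\mathfrak s/M_2(\Lambda)$ in $\Hom_D(V^2,H^2/V^2)$ has its image in
\[
\Hom_{D[T]}(V^2,H^2)/\End_{D[T]}(V^2).
\]
By \eqref{e:hom}, this space has dimension $2d\,(h,v)-d\,(v,v)$. Now \eqref{e:diff} gives \eqref{e:T}.
\end{step}

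\begin{step}[the lower bound]
Let $T\in\mathcal T$. As a $D[T]$-module, $H^2$ is a sum $N\oplus N$, where $N$ has Weyr characteristic $h$. For each $D$-isomorphism $\beta:U\to N$ and each $\varphi\in\End_{D[T]}(N)$, the pair $((\beta,\varphi\beta),T)$ lies in $\mathcal N$. So the fibre of $\mathcal N$ over every point of $\mathcal T$ has dimension at least $u+d\,(h,h)$. The closure of $\mathcal T$ is irreducible, and the locus over which the fibres of the closure of $\mathcal N$ have at least this dimension is constructible. Therefore
\[
\dim\mathcal N\ge\dim\mathcal T+u+d\,(h,h).
\]
Together with \eqref{e:upper} and \eqref{e:T}, this gives $d\sum_i(h_i-v_i)^2\le4\delta$. Since the $h_i-v_i$ are integers,
\[
|\dim_kH-2\dim_kV|=d\,\Bigl|\sum_i(h_i-v_i)\Bigr|\le d\sum_i(h_i-v_i)^2\le4\delta .\qquad\Box
\]
\end{step}

\section{Modules over artin algebras}\label{S2}

\subsection{Introduction}

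Let $R$ be a commutative local artinian ring with residue field $k$, and let $A$ be an $R$-algebra that is finitely generated as an $R$-module. The main example is a finite dimensional algebra over $R=k$. Modules are finitely generated left modules unless we say otherwise. For Auslander--Reiten theory we refer to \cite{ARS}.

We write $J$ for the radical of $A$, $X^\vee$ for the dual of $X$, and $\tau$ for the Auslander--Reiten translation. Let $|X|$ be the length of $X$ over $R$, and put
\[
[X,Y]=|\Hom_A(X,Y)|,\qquad t(X)=[X,A/J].
\]
Then $X$ is generated by $t(X)$ elements, so $|X|\le|A|\,t(X)$. For indecomposable $X$ we put $\delta(X)=\dim_k\End(X)/\rad\End(X)$. This number is constant on $\tau$-orbits.

We study algebras that satisfy the condition
\begin{itemize}
\item[(F)] \emph{for every $n$, there are only finitely many nonisomorphic modules of length $n$.}
\end{itemize}
It does not matter whether length is taken over $R$ or over $A$. The condition is preserved by duality and by Morita equivalence, so we assume that $A$ is basic.

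\begin{theorem}\label{t:top}
If $A$ satisfies \textup{(F)}, then there is a constant $\gamma$ such that
\[
|t(\tau^{-1}X)-t(X)|\le\gamma\,\delta(X)
\]
for every indecomposable module $X$.
\end{theorem}

If a simple module $S$ has no self-extensions, then $X$ is determined by the kernel $K$ of its largest map onto a power of $S$, together with a subspace of $\Ext^1(S,K)$. Theorem \ref{t:sub} applies to this subspace. To allow self-extensions, we replace $S$ by each of the uniserial modules built from it. Condition (F) is assumed throughout this section.

\subsection{Modules with one kind of composition factor}

Fix a primitive idempotent $e$ with simple module $S$. Put $I=A(1-e)A$ and $B=A/I$. The $B$-modules form the category $\mathcal C$ of modules all of whose composition factors are $S$; it is closed under extensions. We write $\bar X=X/IX$. Note that $I^2=I$.

\begin{lemma}\label{l:local}
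The local algebra $B$ is uniserial.
\end{lemma}

\begin{proof}
Put $D=B/\rad B$, $d=\dim_kD$, and $U=\rad B/\rad^2B$. The indecomposable $B$-modules of composition length $2$ correspond to the orbits of $D^*\times D^*$ on the nonzero elements of the $k$-space $\Hom_D(U,D)$. A copy of $k^*$ acts trivially, so each orbit has dimension at most $2d-1$. Since $k$ is infinite, (F) implies $\dim_kU<2d$. Hence $U$ has dimension at most $1$ over $D$ on both sides.
\end{proof}

Thus the indecomposables in $\mathcal C$ are the modules $Y_l=B/\rad^lB$, where $1\le l\le n$ and $Y_n=B$. Put $Y_0=Y_{n+1}=0$. Fix $l$, write
\[
Y=Y_l,\qquad Y'=Y_{l-1}\oplus Y_{l+1},\qquad D=\End(Y)/\rad\End(Y),
\]
and let $p:Y'\to Y$ be the minimal right almost split map in $\mathcal C$. If $l<n$, then $p$ is surjective with kernel isomorphic to $Y$. If $l=n$, then $p$ is the inclusion of the radical. Define functors on all $A$-modules by
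\[
F(X)=\Coker\Hom(X,p),\qquad H(X)=\Ker\Ext^1(p,X).
\]
Every map $Y'\to Y$ and every radical endomorphism of $Y$ factors through $p$. So $F(X)$ is a left $D$-space and $H(X)$ is a right $D$-space.

\begin{lemma}\label{l:FH}
\textup{(a)} The $D$-dimension of $F(X)$ is the multiplicity of $Y$ as a direct summand of $\bar X$.

\textup{(b)} If $N\in\mathcal C$ has no summand $Y$, then $H(N)=0$. If $X\notin\mathcal C$ is indecomposable, then $H(f)=0$ for every $f:X\to Y$.

\textup{(c)} $|H(X)|=|F(\tau^{-1}X)|$.
\end{lemma}

\begin{proof}
(a) We have $F(X)=F(\bar X)$, and $p$ is right almost split in $\mathcal C$.

(b) If $l=n$, then $\Ext^1(Y,-)$ vanishes on $\mathcal C$. If $l<n$, then $H(X)$ is the quotient of $\Hom(Y,X)$ by the maps that extend along the left almost split map $Y\to Y'$ of $\mathcal C$. Both assertions follow.

(c) By the Auslander--Reiten formula, $H(X)$ is dual to the quotient of $F(\tau^{-1}X)$ by the maps $\tau^{-1}X\to Y$ that factor through projective modules. All these maps factor through $p$. For $l<n$ this holds because $p$ is surjective. For $l=n$ it holds because $\tau^{-1}X$ has no projective summand, so that their images lie in $\rad Y$.
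\end{proof}

\subsection{Reduction to a subspace problem}

Let $Z$ be a module. Choose a map $u:Z\to Y^w$ whose components form a basis of $F(Z)$. It induces a split epimorphism $\bar Z\to Y^w$. Consider the exact sequence
\begin{equation}\label{e:KZ}
0\longrightarrow K_Z\longrightarrow Z\oplus Y'^{\,w}\xrightarrow{(u,\ p^w)}Y^w\longrightarrow0,
\end{equation}
and let $W_Z$ be the image of the connecting map $\Hom(Y,Y^w)\to\Ext^1(Y,K_Z)$. Every map $Y'\to Y^w$ lifts to the middle term, so $W_Z$ is a subspace of $H(K_Z)$.

Up to isomorphism, the pair $(K_Z,W_Z)$ depends only on $Z$. Indeed, any other choice has the form $u'=\alpha u+p^w\chi$ with $\alpha\in\Aut(Y^w)$. Since $p^w$ is right minimal, $\alpha p^w=p^w\beta$ for an automorphism $\beta$. Then $(z,y)\mapsto(z,\beta y-\chi z)$ gives an isomorphism of the two sequences \eqref{e:KZ}.

\begin{lemma}\label{l:orbits}
Let $K$ be a module with $F(K)=0$, and let $E$ be the image of $\End(K)$ in $\End_D(H(K))$. Then $E^*$ has finitely many orbits on the subspaces of $H(K)$.
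\end{lemma}

\begin{proof}
A basis of a subspace $W\subset H(K)$ defines an extension
\[
0\longrightarrow K\longrightarrow Z\xrightarrow{\ u\ }Y^w\longrightarrow0 .
\]
Since $I^2=I$, we have $IZ=IK$, and we get an exact sequence $0\to\bar K\to\bar Z\to Y^w\to0$. Its class lies in $H(\bar K)^w$, which is zero by Lemma \ref{l:FH}(a),(b). So the sequence splits, and the components of $u$ form a basis of $F(Z)$.

The map $p^w$ factors through $u$, because $W\subset H(K)$. Hence $(K_Z,W_Z)$ is isomorphic to $(K\oplus Y'^{\,w},W)$. Moreover, $H(Y')=0$. So if $W$ and $W'$ give isomorphic modules $Z$, then some endomorphism of $K$ acts bijectively on $H(K)$ and carries $W$ to $W'$. Its image in $E$ is a unit. The modules $Z$ have bounded length, and (F) completes the proof.
\end{proof}

\begin{lemma}\label{l:pair}
Let $X\notin\mathcal C$ be indecomposable, and put $K=K_X$, $V=W_X$. Then $F(K)=0$,
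\[
|V|=|F(X)|,\qquad H(K)/V\simeq H(X).
\]
If $H(K)\ne0$, then the stabilizer $\Lambda$ of $V$ in the algebra $E$ of Lemma \ref{l:orbits} is local, and $\dim_k\Lambda/\rad\Lambda\le\delta(X)$.
\end{lemma}

\begin{proof}
Write $\bar X=Y^w\oplus X'$, where $X'$ has no summand $Y$, and let $u$ be the projection onto $Y^w$. Then $K$ contains $IX$, and $K/IX\simeq Y'^{\,w}\oplus X'$. Since $I(IX)=IX$, this quotient is $\bar K$. Hence $F(K)=0$.

The radical maps $Y\to Y^w$ lift to $X\oplus Y'^{\,w}$. The other maps do not, since $Y$ is not a summand of this module. Thus $\dim_DV=w=\dim_DF(X)$.

The sequence \eqref{e:KZ} gives a map $H(K)\to H(X\oplus Y'^{\,w})=H(X)$ with kernel $V$. To see that it is surjective, take $\xi\in H(X)$. By Lemma \ref{l:FH}(b), $u_*\xi=0$, so $\xi$ comes from some $\xi'\in\Ext^1(Y,K)$. Every map $Y'\to Y^w$ lifts, so the map $\Ext^1(Y',K)\to\Ext^1(Y',X\oplus Y'^{\,w})$ is injective. Therefore $p^*\xi'=0$, that is, $\xi'\in H(K)$.

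Let $\mathcal E$ be the algebra of endomorphisms $(f,\tilde f,\alpha)$ of the sequence \eqref{e:KZ}. The components of the class of this sequence form a basis of $V$. So $f\in\End(K)$ occurs in such a triple if and only if $fV\subset V$, and $\mathcal E$ maps onto $\Lambda$.

Let $f_X:X\to X$ be the component of $\tilde f$. Taking its residue class defines a homomorphism $\mathcal E\to\End(X)/\rad\End(X)$, whose image is a division algebra of dimension at most $\delta(X)$. Suppose that a triple lies in the kernel. Then $f_X$ is nilpotent, so $f$ is nilpotent on $H(K)/V\simeq H(X)$. The components of $\alpha u$ and of $uf_X$ agree in $F(X)$. So $\alpha$ is nilpotent modulo the radical, and $f$ is nilpotent on $V$ too. Thus the kernel maps to a nil ideal of $\Lambda$, which proves the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{t:top}}

Let $X\notin\mathcal C$ be indecomposable, and let $K$, $V$, $E$ be as in Lemma \ref{l:pair}. The ring $R$ acts on $H(K)$ through $D$, hence through $k$. So $E$ is a $k$-algebra. Lemma \ref{l:orbits}, applied to $K^2$, gives the hypothesis of Theorem \ref{t:sub} for $H(K)$. By that theorem and Lemmas \ref{l:FH}(c) and \ref{l:pair},
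\[
\bigl|\,|F(\tau^{-1}X)|-|F(X)|\,\bigr|=\bigl|\,|H(K)|-2|V|\,\bigr|\le4\delta(X).
\]
(If $H(K)=0$, the left-hand side is zero.)

By Lemma \ref{l:FH}(a), the sum of the numbers $|F(X)|$ over $l=1,\dots,n$ is $[X,S]$. The sum of the numbers $[X,S]$ over all simple modules $S$ is $t(X)$. This proves the theorem for all $X$ outside the categories $\mathcal C$. These contain finitely many indecomposables, which we take into account by increasing $\gamma$. \hfill$\Box$

\section{The second Brauer--Thrall conjecture}\label{S3}

\subsection{Introduction}\label{s3.1}

An algebra is of \emph{strongly unbounded type} if, for infinitely many $n$, it has infinitely many nonisomorphic indecomposable modules of length $n$. The two conjectures of Brauer and Thrall were published by Jans \cite{Jan}. The first says that a representation-infinite algebra has indecomposable modules of arbitrarily large length. It was proved by Roiter \cite{Roi}, and for artin algebras by Auslander \cite{Aus}. The second says that a representation-infinite algebra over an infinite field is of strongly unbounded type.

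Nazarova and Roiter \cite{NR} approached the second conjecture through matrix problems. For algebraically closed fields it was proved by Bautista \cite{Bau} in characteristic not $2$ and by Bongartz \cite{Bon} in general. Their proofs use coverings and the multiplicative basis theorem \cite{BGRS}. The case of a perfect field follows by extension of scalars. This reduction fails for other fields.

\begin{example}
Let $k=\mathbb F_p(s)$ with $p\ge5$, and let $A$ be the algebra of upper triangular $2\times2$ matrices over $k(s^{1/p})$. It has three indecomposable modules. But $A\otimes_k\bar k$ is the algebra of upper triangular $2\times2$ matrices over $\bar k[x]/(x^p)$, which is representation-infinite. So families of modules over $\bar k$ need not come from $A$.
\end{example}

To our knowledge, the conjecture has remained open over imperfect fields. Two neighbouring problems were settled recently: a finiteness criterion in terms of composition factors for all artin algebras \cite{CCWX}, and the third Brauer--Thrall conjecture over algebraically closed fields \cite{Eno}.

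Smal\o\ \cite{Sma} proved that an artin algebra is of strongly unbounded type as soon as it fails (F). Crawley-Boevey \cite{CB} related this property to generic modules. The \emph{endolength} of a module, not necessarily finitely generated, is its length over its endomorphism ring. A module is \emph{generic} if it is indecomposable, of finite endolength, and not finitely generated. A \emph{character} is a function $\chi$ from finitely generated modules to nonnegative integers that is additive on direct sums and satisfies
\[
\chi(Z)\le\chi(Y)\le\chi(X)+\chi(Z)
\]
for all exact sequences $X\to Y\to Z\to0$. For an artin algebra $A$ we use the following results of \cite[Sections 5, 7 and 9]{CB}.
\begin{itemize}
\item[(CB1)] Every character is a finite sum of characters $\chi_G$. Here $G$ is an indecomposable right module of finite endolength, and $\chi_G(X)$ is the length of $G\otimes_AX$ over $\End(G)$.
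\item[(CB2)] If $A$ has infinitely many nonisomorphic finitely generated indecomposable modules of bounded endolength, then it has a generic module.
\item[(CB3)] If $A$ has a generic module and its simple modules are infinite sets, then it is of strongly unbounded type.
\end{itemize}

\begin{theorem}\label{t:main}
Let $A$ be a representation-infinite artin algebra over a commutative local artinian ring with infinite residue field; for instance, a representation-infinite finite dimensional algebra over any infinite field. Then $A$ is of strongly unbounded type.
\end{theorem}

\begin{corollary}\label{c:generic}
Every representation-infinite artin algebra has a generic module.
\end{corollary}

The next statement was derived in \cite[Section 2.5]{Ser} for algebras over algebraically closed fields.

\begin{corollary}\label{c:matrices}
An artin algebra $A$ over a commutative local artinian ring with infinite residue field is representation-finite if and only if, for every $n$, the $n\times n$ matrices over $A$ fall into finitely many classes under the transformations $M\mapsto SMT$ with $S,T\in GL_n(A)$.
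\end{corollary}

To prove Theorem \ref{t:main}, we suppose that $A$ is representation-infinite and satisfies (F). We then find a sequence of the following kind in the Auslander--Reiten quiver.

\begin{definition}
A sequence of indecomposable modules $M_1,M_2,\dots$ is \emph{linear} if $|M_m|\to\infty$ and, for every module $X$, the sequence $[X,M_{m+1}]-[X,M_m]$ is eventually constant.
\end{definition}

In Section \ref{s3.2} we show that a linear sequence contradicts (F). In Section \ref{s3.3} we find either a linear sequence or a long regular strip in the quiver, which we call a ray. In Section \ref{s3.4} we show that a ray contains a linear sequence.

The use of additive functions in Section \ref{s3.3} follows Happel, Preiser and Ringel \cite{HPR}, Webb \cite{Web}, and Kerner and Zacharia \cite{KZ}. Generic modules were obtained from tubes by Krause \cite{Kra}.

\subsection{Three lemmas}\label{s3.2}

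\begin{lemma}\label{l:linear}
An algebra with a linear sequence does not satisfy \textup{(F)}.
\end{lemma}

\begin{proof}
The function $\chi(X)=\lim[X,M_m]/m$ takes integer values, so it is a character. It is nonzero, since $[A,M_m]=|M_m|$ is unbounded. Write it as in (CB1), and suppose that all the modules $G$ are finitely generated. Then $G=N_i^\vee$ for indecomposable modules $N_i$, and
\[
\chi(X)=\sum_i[X,N_i]/\delta(N_i).
\]
Let $N_1\to N'$ be the minimal left almost split map, with cokernel $N''$. For every module $M$, the number $[N_1,M]-[N',M]+[N'',M]$ is $\delta(N_1)$ times the multiplicity of $N_1$ in $M$. So $\chi(N_1)-\chi(N')+\chi(N'')$ is positive by the formula for $\chi$, and zero by the definition of $\chi$.

This contradiction shows that $A$ has a generic right module. By (CB3) and duality, (F) fails.
\end{proof}

For an exact sequence $\mathfrak s:0\to L\to E\to N\to0$, put
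\[
\mathfrak s(X)=\Coker\bigl(\Hom(X,E)\to\Hom(X,N)\bigr).
\]
We have $|\mathfrak s(X)|=[X,L]-[X,E]+[X,N]$.

An irreducible map $a:M\to M'$ between indecomposables is injective or surjective. We complete it to a triangle
\[
M\xrightarrow{\ a\ }M'\xrightarrow{\ \pi\ }c\xrightarrow{\ \xi\ }M[1]
\]
in the bounded derived category. The \emph{cone} $c$ is $C$ with $C=\Coker a$ in the first case, and $C[1]$ with $C=\Ker a$ in the second. Part (a) of the next lemma is a form of the criterion of Auslander and Reiten for irreducible maps \cite[Section V.5]{ARS}.

\begin{lemma}\label{l:irr}
\textup{(a)} For every module $X$ and every morphism $f:X\to c$, either $f$ factors through $\pi$, or $\pi$ factors through $f$.

\textup{(b)} If $|C|$ exceeds $|A/J|$ and $|\tau^{-1}(A/J)|$, then $t(C)=|t(M')-t(M)|$.
\end{lemma}

\begin{proof}
(a) The class $\xi f$ defines an exact sequence $0\to M\to Y\to X\to0$. There is a morphism from its triangle to the triangle of $a$, with components $1_M$, a map $Y\to M'$, and $f$. So $a$ factors as $M\to Y\to M'$. If the first map is a split monomorphism, then $\xi f=0$ and $f$ factors through $\pi$. Otherwise the second map is a split epimorphism, and $\pi$ factors through $f$.

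(b) Let $a$ be injective. By (a), a map $X\to C$ that does not lift to $M'$ is surjective. So all maps $\tau^{-1}(A/J)\to C$ lift. By the defect formula \cite[Section IV.4]{ARS}, all maps $M\to A/J$ extend to $M'$. Hence $t(M')=t(M)+t(C)$.

Let $a$ be surjective. By the dual of (a), a map $C\to X$ that does not extend to $M$ is injective. So all maps $C\to A/J$ extend, and $t(M)=t(C)+t(M')$.
\end{proof}

\begin{lemma}\label{l:exact}
Put $T=A^\vee\oplus A/J\oplus J$. If $\mathfrak s:0\to L\to E\to N\to0$ satisfies $\mathfrak s(T)=0$, then there is an exact sequence
\[
0\to\tau^{-1}L\to\tau^{-1}E\to\tau^{-1}N\to0
\]
whose maps represent the translates of the maps of $\mathfrak s$.
\end{lemma}

\begin{proof}
Since $\mathfrak s(A/J)=0$, the functor $\Hom(A/J,-)$ is exact on $\mathfrak s$. The functor $\Ext^1(A/J,-)$ is a quotient of $\Hom(J,-)$, and $\mathfrak s(J)=0$. So it is exact on $\mathfrak s$ as well. These two functors determine the terms of minimal injective copresentations. Hence the horseshoe lemma, applied to the minimal copresentations of $L$ and $N$, gives a minimal copresentation of $E$.

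Apply $\Hom(A^\vee,-)$ to these copresentations. The snake lemma gives an exact sequence
\[
\Hom(A^\vee,E)\to\Hom(A^\vee,N)\to\tau^{-1}L\to\tau^{-1}E\to\tau^{-1}N\to0 .
\]
The first map is surjective, because $\mathfrak s(A^\vee)=0$.
\end{proof}

\subsection{The graph of orbits}\label{s3.3}

In this section and the next, $A$ is basic, connected and representation-infinite, and satisfies (F). Note that $t$ is additive on every almost split sequence whose first term is not simple.

\begin{definition}\label{d:ray}
A \emph{ray} is a sequence of pairwise nonisomorphic indecomposable modules $M_0,M_1,\dots$ such that no $M_j$ is injective or simple, $\delta(M_j)$ does not depend on $j$, and for all $j\ge1$ there are almost split sequences
\begin{equation}\label{e:mesh}
0\to M_j\to M_{j+1}\oplus\tau^{-1}M_{j-1}\to\tau^{-1}M_j\to0 .
\end{equation}
\end{definition}

\begin{lemma}\label{l:graph}
One of the algebras $A$ and $A^{\mathrm{op}}$ has a linear sequence or a ray.
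\end{lemma}

\begin{proof}
The Auslander--Reiten quiver is locally finite, and all its components are infinite \cite[Section VI.1]{ARS}.

Suppose first that all $\tau$-orbits are finite. Then all but finitely many indecomposables are periodic, so the stable quiver has an infinite periodic component. By \cite{HPR}, this component is a tube. Only finitely many of its modules are simple or adjacent to nonperiodic modules. So a sectional path that starts far enough from the mouth and leads away from it is a ray.

Otherwise, after passing to $A^{\mathrm{op}}$ if necessary, there is a module $X_0$ whose translates $\tau^{-n}X_0$, $n\ge0$, are nonzero and pairwise distinct. In every $\tau$-orbit $v$ with this property choose a module $X_v$.

Only finitely many modules are adjacent to projective or injective ones. So for large $n$, the middle terms of the almost split sequences starting in $\tau^{-n}X_v$ are translates of each other. Their summands are not periodic, since a finite orbit has finitely many neighbours. Hence these middle terms have the form
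\begin{equation}\label{e:middle}
\bigoplus_{w,s}(\tau^{-n-s}X_w)^{a_{vws}},
\end{equation}
with multiplicities independent of $n$. Put $a_{vw}=\sum_sa_{vws}$. Then $a_{vw}\ne0$ if and only if $a_{wv}\ne0$. Let $\Delta$ be the connected component containing the orbit of $X_0$ in the valued graph defined by the $a_{vw}$.

By (F) and Theorem \ref{t:top}, for every $v$
\begin{equation}\label{e:growth}
\text{$t(\tau^{-n}X_v)$ tends to infinity and has bounded increments.}
\end{equation}

\medskip
\emph{Case 1: $\Delta$ is finite.} Consider the square matrix $\mathsf C(z)$ with entries
\[
\mathsf C_{vw}(z)=(1+z)\delta_{vw}-\sum_sa_{vws}z^s,\qquad v,w\in\Delta ,
\]
where $\delta_{vw}$ is the Kronecker symbol. Its determinant $P(z)$ is nonzero. Indeed, a linear relation between its rows over $\mathbb Z[z,z^{-1}]$ would give a linear relation between the classes $[L]-[E]+[N]$ of distinct almost split sequences in the free abelian group on the indecomposables. There is no such relation, since $\mathfrak s(N)\ne0$ for the almost split sequence $\mathfrak s$ ending in $N$ and for no other.

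Let $X$ be any module, and put $x_v(n)=[X,\tau^{-n}X_v]$. For large $n$, the functor $\Hom(X,-)$ is exact on the sequences with middle terms \eqref{e:middle}. So each $x_v$ eventually satisfies the linear recurrence with characteristic polynomial $P$. Moreover, $x_v(n)=O(n)$ by \eqref{e:growth}.

The rational function $\sum_nx_v(n)z^n$ therefore has no poles in the open unit disc. By Fatou's lemma, its reduced denominator may be taken in $\mathbb Z[z]$ with constant term $1$. By Kronecker's theorem, its poles are roots of unity. Their inverses are roots of $P$, so their orders divide a number $q$ that depends only on $P$. Thus $x_v(qm)$ is eventually a polynomial in $m$ of degree at most $1$. The sequence $\tau^{-qm}X_0$, $m\ge1$, is linear.

\medskip
\emph{Case 2: $\Delta$ is infinite.} By \eqref{e:growth} and the additivity of $t$, the ratio of the numbers $t(\tau^{-n}X_v)$ for two adjacent orbits stays bounded as $n\to\infty$. So along a suitable subsequence all the limits
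\[
f(v)=\lim t(\tau^{-n}X_v)/t(\tau^{-n}X_0)
\]
exist and are positive. They satisfy $2f(v)=\sum_wa_{vw}f(w)$.

The graph $\Delta$ has no loops. Indeed, $a_{vvs}\ne0$ implies $a_{v,v,1-s}\ne0$, so a loop gives $a_{vv}\ge2$ and forces $\Delta=\{v\}$. A connected valued graph with a positive additive function has no proper Euclidean subgraph: pair the function with the positive null vector of the subgraph. Hence $\Delta$ is one of $A_\infty$, $B_\infty$, $C_\infty$, $D_\infty$, $A_\infty^\infty$; see \cite{HPR}.

Each of these graphs contains an infinite path $v_0,v_1,\dots$ of simply laced edges in which $v_j$, $j\ge1$, has no neighbours other than $v_{j-1}$ and $v_{j+1}$. Omit an initial segment, so that no module in these orbits is simple, projective or injective, or adjacent to a projective or injective module. Then \eqref{e:middle} describes all almost split sequences in these orbits. Choose $M_0\in v_0$, and let $M_{j+1}$ be the successor of $M_j$ in $v_{j+1}$. The sequences \eqref{e:mesh} are almost split, and $\delta(M_j)$ is constant because the edges are simply laced. So we have a ray.
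\end{proof}

\subsection{Rays}\label{s3.4}

\begin{lemma}\label{l:ray}
If $M_0,M_1,\dots$ is a ray, then for some $q\ge1$ the sequence $M_q,M_{2q},\dots$ is linear.
\end{lemma}

\begin{proof}
By (F), $|M_j|\to\infty$. Put
\[
\partial_j(X)=[X,M_j]-[X,M_{j-1}].
\]
We will show that each sequence $\partial_j(X)$ is bounded and that, for a number $q$ independent of $X$, it is eventually monotone on the residue classes modulo $q$.

\setcounter{step}{0}
\begin{step}[the cones are bounded]
The additivity of $t$ on \eqref{e:mesh} shows that
\[
\bigl(t(M_{j+1})-t(M_j)\bigr)-\bigl(t(\tau^{-1}M_j)-t(M_j)\bigr)
\]
does not depend on $j$. The second bracket is bounded by Theorem \ref{t:top}, hence so is the first. Choose irreducible maps $M_{j-1}\to M_j$, with cones $c_j$. By Lemma \ref{l:irr}(b) and (F), the $c_j$ fall into finitely many isomorphism classes. Since
\[
-|\Hom(X,c_j[-1])|\le\partial_j(X)\le|\Hom(X,c_j)|,
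\]
the sequence $\partial_j(X)$ is bounded for each $X$.
\end{step}

\begin{step}[two parts of the ray]
Put $n_0=|T|$, where $T$ is the module of Lemma \ref{l:exact}. There are infinitely many $i\ge1$ such that $|M_j|\ge|M_i|>n_0$ for all $j\ge i$. By Step 1 and (F), we can choose two of them, $i\ne i'$, with $c_i\simeq c_{i'}$ and
\begin{equation}\label{e:small}
\partial_i(X)=\partial_{i'}(X)\quad\text{whenever }|X|\le n_0 .
\end{equation}
Identify the two cones. By Lemma \ref{l:irr}(a), we may suppose, interchanging $i$ and $i'$ if necessary, that $M_i\to c_i$ factors through $M_{i'}\to c_{i'}$. Put $L_j=M_{i+j}$ and $N_j=M_{i'+j}$ for $j\ge-1$.

We prove the following statement by induction on $j\ge0$.
\begin{itemize}
\item[$(*_j)$] There are irreducible maps $a:L_{j-1}\to L_j$ and $b:N_{j-1}\to N_j$ and an exact sequence
\[
\mathfrak s_j:\quad0\longrightarrow L_{j-1}\xrightarrow{(a,\ g)}L_j\oplus N_{j-1}\xrightarrow{(g',\ -b)}N_j\longrightarrow0
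\]
such that $\mathfrak s_j(X)=0$ whenever $|X|\le n_0+|L_j|-|L_0|$.
\end{itemize}

Such a sequence is exact precisely when $(g,g')$ is a morphism from $a$ to $b$ that induces an isomorphism of cones. Conversely, suppose that $a$ and $b$ have the same cone and that their maps to it satisfy $\pi_a=\pi_bg'$. Completing $g'$ to a morphism of triangles gives an exact sequence of this form. A map $f:X\to N_j$ is then zero in $\mathfrak s_j(X)$ if and only if $\pi_bf$ factors through $\pi_a$. In all cases
\begin{equation}\label{e:defect}
|\mathfrak s_j(X)|=\partial_{i'+j}(X)-\partial_{i+j}(X).
\end{equation}
So $(*_0)$ follows from \eqref{e:small}.
\end{step}

\begin{step}[the construction of $\mathfrak s_{j+1}$]
Suppose that $(*_j)$ holds. Since $|L_j|\ge|L_0|$, we have $\mathfrak s_j(T)=0$. Lemma \ref{l:exact} gives an exact sequence
\[
0\longrightarrow\tau^{-1}L_{j-1}\xrightarrow{(\tilde a,\ \tilde g)}\tau^{-1}L_j\oplus\tau^{-1}N_{j-1}\xrightarrow{(\tilde g',\ -\tilde b)}\tau^{-1}N_j\longrightarrow0 ,
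\]
in which $\tilde a$, $\tilde b$, $\tilde g'$ represent the translates of $a$, $b$, $g'$. The maps $\tilde a$ and $\tilde b$ are irreducible, because $\tau^{-1}$ is an equivalence of stable categories. They have the same cone $c$, and the maps
\[
\rho_a:\tau^{-1}L_j\to c,\qquad\rho_b:\tau^{-1}N_j\to c
\]
satisfy $\rho_a=\rho_b\tilde g'$.

Complete $\tilde a$ to a minimal right almost split map
\[
(s,\tilde a):L_{j+1}\oplus\tau^{-1}L_{j-1}\to\tau^{-1}L_j .
\]
The resulting sequence \eqref{e:mesh} contains an irreducible map $a^+:L_j\to L_{j+1}$, and its exactness identifies the cone of $a^+$ with $c$. We obtain a triangle
\[
L_j\xrightarrow{\ a^+\ }L_{j+1}\xrightarrow{\ \pi_a\ }c\xrightarrow{\ \xi_a\ }L_j[1],\qquad\pi_a=\rho_as .
\]
If $f$ is a radical map ending in $\tau^{-1}L_j$, then $f$ factors through $(s,\tilde a)$, so $\rho_af$ factors through $\pi_a$. The map $\rho_a$ itself does not factor through $\pi_a$, for otherwise the identity of $\tau^{-1}L_j$ would factor through $(s,\tilde a)$. Hence the class
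\[
\alpha_a=\xi_a\rho_a\in\Ext^1(\tau^{-1}L_j,L_j)
\]
is nonzero and is annihilated by all radical endomorphisms of $\tau^{-1}L_j$. Define $b^+$, $\pi_b$, $\xi_b$, $\alpha_b$ from $\tilde b$ in the same way.

The map $\tilde g's$ is radical, so $\pi_a=\rho_b\tilde g's$ factors through $\pi_b$. As explained in Step 2, this gives an exact sequence $\mathfrak s_{j+1}$ for $a^+$ and $b^+$.

Before choosing it we make one normalization. The Auslander--Reiten formula gives a nondegenerate pairing $\langle\ ,\ \rangle$ between $\Ext^1(\tau^{-1}N,M)$ and the space of maps $M\to N$ modulo those that factor through injectives. It satisfies
\begin{equation}\label{e:pairing}
\langle\zeta\circ\tau^{-1}\psi,\ h\rangle=\langle\zeta,\psi h\rangle,\qquad
\langle h[1]\circ\zeta,\ \varphi\rangle=\langle\zeta,\varphi h\rangle .
\end{equation}
So $\langle\alpha_a,-\rangle$ and $\langle\alpha_b,-\rangle$ vanish on radical endomorphisms, and $\langle\alpha_b,\varphi\rangle\ne0$ for some automorphism $\varphi$ of $N_j$. Replacing $b^+$ and $\xi_b$ by $b^+\varphi^{-1}$ and $\varphi[1]\xi_b$, we may assume that
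\begin{equation}\label{e:norm}
\langle\alpha_b,1\rangle\ne0 .
\end{equation}
\end{step}

\begin{step}[the vanishing of $\mathfrak s_{j+1}(X)$]
Suppose that $|X|\le n_0+|L_{j+1}|-|L_0|$ and that $f:X\to N_{j+1}$ is nonzero in $\mathfrak s_{j+1}(X)$. Then $\pi_bf$ does not factor through $\pi_a$. By Lemma \ref{l:irr}(a), $\pi_a=\pi_bfh$ for some $h:L_{j+1}\to X$.

Complete $\pi_bf$ to a triangle $X_1\to X\to c\to X_1[1]$. The object $X_1$ is a module. Indeed, if $c=C$, then $\pi_bf$ is surjective and $X_1$ is its kernel; if $c=C[1]$, then $X_1$ is an extension of $X$ by $C$. In both cases
\begin{equation}\label{e:X1}
|X_1|=|X|-|L_{j+1}|+|L_j|\le n_0+|L_j|-|L_0|<|L_j| .
\end{equation}
Completing $h$ and $f$ to morphisms of triangles that are the identity on $c$, we get maps $h_1:L_j\to X_1$ and $f_1:X_1\to N_j$ with
\[
(f_1h_1)[1]\circ\xi_a=\xi_b .
\]
Put $\zeta=\xi_a\rho_b\in\Ext^1(\tau^{-1}N_j,L_j)$. By \eqref{e:pairing} and \eqref{e:norm},
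\begin{equation}\label{e:nonzero}
\langle\zeta,f_1h_1\rangle=\langle\xi_b\rho_b,1\rangle=\langle\alpha_b,1\rangle\ne0 .
\end{equation}

On the other hand, $\mathfrak s_j(X_1)=0$ by $(*_j)$ and \eqref{e:X1}. So $f_1$ factors through $(g',-b)$, and
\[
f_1h_1=g'e+bh_2 ,
\]
where $e\in\End(L_j)$ factors through $X_1$ and $h_2:L_j\to N_{j-1}$. Since $|X_1|<|L_j|$, the map $e$ is radical. We have $\zeta\tilde g'=\xi_a\rho_a=\alpha_a$ and $\zeta\tilde b=0$. Hence
\[
\langle\zeta,f_1h_1\rangle=\langle\zeta\tilde g',e\rangle+\langle\zeta\tilde b,h_2\rangle=\langle\alpha_a,e\rangle=0 ,
\]
contrary to \eqref{e:nonzero}. This proves $(*_{j+1})$.
\end{step}

By \eqref{e:defect}, $\partial_{i'+j}(X)\ge\partial_{i+j}(X)$ for all $j\ge0$ and all $X$. Put $q=|i'-i|$. On each residue class modulo $q$, the bounded sequence of integers $\partial_j(X)$ is eventually monotone, hence eventually constant. The difference $[X,M_{(m+1)q}]-[X,M_{mq}]$ is a sum of $q$ consecutive terms of this sequence, so it is eventually constant too.
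\end{proof}

\subsection{Proofs of Theorem \ref{t:main} and its corollaries}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume that $A$ is basic and connected. If $A$ satisfied (F), then so would $A^{\mathrm{op}}$. By Lemmas \ref{l:graph} and \ref{l:ray}, one of them would have a linear sequence, contrary to Lemma \ref{l:linear}. So $A$ has infinitely many indecomposable modules of some length. By \cite{Sma}, it is of strongly unbounded type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:generic}]
We may assume that the ground ring $R$ is local. If its residue field is infinite, apply Theorem \ref{t:main} and (CB2).

Suppose that the residue field is finite. Let $R'$ be the strict henselization of $R$. It is a local artinian ring with infinite residue field, and it is the union of finite \'etale local extensions $R_i$ of $R$. Put $A'=A\otimes_RR'$. Every $A'$-module has the form $M'=M\otimes_{R_i}R'$ for some $i$ and some $A\otimes_RR_i$-module $M$. Since $R_i$ is separable over $R$, the module $M'$ is a direct summand of $M\otimes_RR'$.

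The algebra $A'$ is representation-infinite. For suppose that its indecomposables were $M_1',\dots,M_r'$, defined over a common ring $R_i$ by $M_1,\dots,M_r$. For an indecomposable $A$-module $X$, a decomposition of $X\otimes_RR'$ is defined over some larger ring $R_{i'}$. Restricting to $A$, we find that $X$ is a summand of one of the $M_j$. So $A$ would be representation-finite.

By Theorem \ref{t:main}, there are infinitely many indecomposable modules $M'$ of some length $n$ over $R'$. The corresponding modules $M$, viewed as $A$-modules, have endolength at most $n$, and so do their indecomposable summands $X$. Each $M'$ is a summand of some $X\otimes_RR'$, so there are infinitely many such $X$. Now apply (CB2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:matrices}]
A map $A^n\to A^n$ is the direct sum of a minimal presentation of its cokernel, an isomorphism of projective modules, and a map from a projective module to $0$. By the Krull--Schmidt theorem, two $n\times n$ matrices are therefore equivalent if and only if their cokernels are isomorphic.

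These cokernels have bounded length. Conversely, all modules of a given length are cokernels of $n\times n$ matrices for a single $n$. So the condition on matrices is equivalent to (F). By Theorem \ref{t:main}, (F) holds if and only if $A$ is representation-finite.
\end{proof}

\end{document}
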